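\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\numberwithin{theorem}{subsection}

\title{Type II smoothing in Ricci flow is not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Angenent, Daskalopoulos and \v Se\v sum continued a mean curvature flow through a Type II singularity while keeping its mean curvature bounded. We show that a Ricci flow can be continued in this way with bounded scalar curvature, and that the bound does not determine the continuation.

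We construct a Ricci flow on $K3\times S^1$ that becomes singular at sixteen points at time $t=0$ and has two continuations to $t>0$. Both are smooth flows on closed manifolds with uniformly bounded scalar curvature, and the two manifolds are not homotopy equivalent. Products give examples in every dimension $n\ge5$.
\end{abstract}

\maketitle

\section{Introduction}

A family of metrics $g(t)$ on a closed manifold $M^n$ moves by the Ricci flow if
\begin{equation}
\frac{\pd g}{\pd t}=-2\Ric .\tag{RF}
\end{equation}
At a finite singular time the curvature tensor is unbounded \cite{H}, and so is the Ricci tensor \cite{Se}. The extension problem asks whether the scalar curvature $R$ can stay bounded. Its counterpart for mean curvature flow concerns the mean curvature. There, Stolarski \cite{S1} proved that some of Vel\'azquez' Type II solutions \cite{V} have bounded mean curvature. Angenent, Daskalopoulos and \v Se\v sum \cite{ADS} then continued these solutions past the singular time with the bound intact. They produce one such continuation and do not decide whether it is the only one.

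For the Ricci flow, $R$ must blow up if $n\le3$, by the Hamilton--Ivey estimate \cite{H}, and if $n=4$, by the recent preprint \cite{O2}. In high dimensions, Stolarski's conical singularities \cite{S2} can have bounded scalar curvature \cite{O1}. These results end at the singular time. When $R$ is bounded no volume is lost in the singularity, and one may hope for a canonical continuation. Canonical continuations do exist for $n=3$ \cite{KL,BK} and for K\"ahler--Ricci flow on projective manifolds \cite{ST,CHL}.

Angenent and Knopf \cite{AK} found a failure of uniqueness in a different regime. They construct noncompact shrinking solitons, in dimensions $5\le n\le9$, that can be continued by several expanding solitons. In their examples $R$ blows up like $1/|t|$, and the ambiguity comes from an unstable Ricci flat cone.

Here we show that uniqueness fails on closed manifolds, with $R$ bounded before and after the singular time, and with singularity models that are hyperk\"ahler and hence linearly stable. The flow has to choose whether or not to change the topology of the manifold.

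We do not know whether our two continuations are the only ones with bounded $R$. Nor do we address the question from \cite{ADS} about bounded mean curvature for hypersurfaces of dimensions three to six.

\subsection{Outline}
Following \cite{KL}, a \emph{Ricci flow spacetime} is a smooth manifold $\cM$ with a submersion $t:\cM\to\R$, a vector field $\pd_{\mathfrak t}$ with $\pd_{\mathfrak t}t=1$, and a smooth family of metrics $g$ on the slices $M_t$, such that $\cL_{\pd_{\mathfrak t}}g=-2\Ric$. Over an interval on which it is a bundle with closed fibers, it is an ordinary solution of (RF).

Our slices are bundles over a circle with coordinate $z$. The fibers are Kummer $K3$ surfaces whose sixteen necks are Eguchi--Hanson spaces $X_\zeta$. The parameter $\zeta(z,t)\in\R^3$ nearly solves the heat equation, and we make it vanish to high order at $(z,t)=(0,0)$. Since $X_\zeta$ and $X_{-\zeta}$ are isometric, the metric at $t=0$ does not record the relative sign of $\zeta$ on the two sides of $z=0$. Each choice of this sign leads to a continuation.

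We prove the following.

\subsection{Main Theorem}
{\itshape Let $m\ge200$ be an integer. There exist $t_0>0$ and two Ricci flow spacetimes $\cM^+$, $\cM^-$ over $[-t_0,t_0]$, with five dimensional slices $M^\pm_t$, such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $\cM^+$ and $\cM^-$ coincide for $t\le0$.
\item For $t\ne0$ the slices are closed. For $t<0$ they are diffeomorphic to $K3\times S^1$, and so is $M^+_t$ for $t>0$. For $t>0$, $M_t^-$ is a $K3$ bundle over $S^1$ with second Betti number $6$ instead of $22$.
\item The metric completion of $M_0$ is compact and adds sixteen points. The slices $M^\pm_t$ converge to it in the Gromov--Hausdorff sense as $t\to0$ from either side.
\item The scalar curvature satisfies $\sup_{\cM^\pm}|R|<\infty$, while
\[
c\,|t|^{-m+1/2}\le \max_{M^\pm_t}|\Rm|\le C\,|t|^{-m}\qquad(0<|t|\le t_0).
\]
\end{enumerate}}

Taking products with flat tori gives the next statement. By the results quoted above, its range of dimensions cannot be enlarged.

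\begin{corollary}
For every $n\ge5$ there is a Ricci flow on a closed $n$-manifold that forms a Type II singularity and can be continued past it in two ways, with uniformly bounded scalar curvature throughout, on closed manifolds that are not homotopy equivalent.
\end{corollary}

The main difficulty is that the two solutions must have exactly the same past, although that past has to be tuned in order to become singular. We therefore construct both solutions at once, with solution operators that do not look beyond $t=0$ when they act on $t\le0$. Section~\ref{sec-formal} describes the solutions formally, and section~\ref{sec-approx} builds approximate solutions. In section~\ref{sec-existence} we correct them to exact ones. In section~\ref{sec-R} we bound $R$ and finish the proof.

Several ingredients come from earlier work. The use of a caloric function that vanishes to high order is Vel\'azquez' idea \cite{V}. Eguchi--Hanson spaces were glued into Ricci flows by Brendle--Kapouleas \cite{BrK} and Deruelle--Ozuch \cite{DO}, and they appear as singularity models in \cite{App}. Slowly varying families of them, or of $K3$ surfaces, are used in \cite{JK,Do}. The symmetry $\zeta\mapsto-\zeta$ is the Weyl group symmetry of \cite{Kr}, which also underlies Atiyah's flop \cite{At}. Linear estimates by blow-up and a Liouville theorem are standard; see e.g.\ \cite{W,S1}.

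\section{Formal description of the solutions}\label{sec-formal}

\subsection{The inner region}
The hyperk\"ahler quotient construction \cite{HKLR,Kr} puts all Eguchi--Hanson spaces into one smooth family. Tensors on the fibers of a submersion will be called \emph{vertical}. The next lemma is proved in the appendix.

\begin{lemma}\label{lem-EH}
There is a submersion $\zeta:\cX^7\to\R^3$ with Ricci flat metrics $g_\zeta$ on its fibers $X_\zeta$, lifts $H_i$ of $\pd/\pd\zeta^i$, and a function $r\ge0$ with $r^4$ smooth and $H_ir^4=0$, for which the following holds. Let $D_i$ be the Lie derivative of vertical tensors along $H_i$, and put
\begin{gather*}
\rho=(2|\zeta|)^{1/2},\qquad \varrho=(r^4+\rho^4)^{1/4},\qquad o_i=D_ig,\\
\Gamma_{ij}=D_io_j-\tfrac12(o_ig^{-1}o_j+o_jg^{-1}o_i).
\end{gather*}
\begin{enumerate}[label=\upshape(\alph*)]
\item $X_0$ is the flat cone $(\R^4\setminus\{0\})/\pm1$. For $\zeta\ne0$, $X_\zeta\cong T^*S^2$ is an Eguchi--Hanson space with zero section $S_\zeta=\{r=0\}$. Rotations of $\zeta$ lift to symmetries of the family. There are dilations that multiply lengths and $r$ by $\tau$, and $\zeta$ by $\tau^2$. The set $\{\varrho=1\}$ is compact.
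\item The set $\{r>0\}$ has coordinates $(x,\zeta)\in X_0\times\R^3$ with $r=|x|$. In them $H_i=\pd_{\zeta^i}+V_i$, and for $r\ge\rho$
\[
g_\zeta-g_0=O(|\zeta|^2r^{-4}),\qquad V_i=O(|\zeta|r^{-3}).
\]
Everywhere $o_i=O(|\zeta|\varrho^{-4})$, $\Gamma_{ij}=O(\varrho^{-4})$ and $[H_i,H_j]=O(\varrho^{-3})$. The corresponding scale invariant bounds hold for all derivatives.
\item The map $(x,\zeta)\mapsto(x,-\zeta)$ extends to an involution $\iota$ of $\cX$ that is an isometry on fibers and takes $H_i$ to $-H_i$. When followed by transport from $-\zeta$ back to $\zeta$ within $\R^3\setminus\{0\}$, it reverses the homology class of $S_\zeta$.
\item The $o_i$ are trace free and divergence free. For $\zeta\ne0$ and a constant $\kappa>0$,
\[
\int_{X_\zeta}\langle o_i,o_j\rangle=\kappa\delta_{ij},\qquad\int_{X_\zeta}\langle\Gamma_{ij},o_k\rangle=0 .
\]
\item On $X_\zeta$ one has $\Delta\varrho^{-\beta}\le-\beta(2-\beta)\varrho^{-\beta-2}$ for $0<\beta<2$.
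\item For $\zeta\ne0$ the Lichnerowicz Laplacian of $X_\zeta$ is nonpositive on $L^2$. Its kernel among tensors that are $O(\varrho^{-\beta})$ for some $\beta>0$ is spanned by the $o_i$.
\end{enumerate}
\end{lemma}

For $\lambda\in\R^3$ we write $\lambda\cdot o=\lambda^io_i$.

\subsection{The slow variables}\label{sec-slow}
Let $\zeta(z,t)\ne0$ be smooth, and place $X_{\zeta(z,t)}$ over the point $(z,t)$. Let $Z$ and $T$ be the lifts of $\pd_z$ and $\pd_t$ given by $\zeta_z^iH_i$ and $\zeta^i_tH_i$. On each time slice let $G=dz^2+g_\zeta$ be the metric for which $Z$ is a unit normal to the fibers.

A prime denotes the Lie derivative along $Z$. The tensor $g'=\zeta_z\cdot o$ is trace free and divergence free, so the Gauss--Codazzi and Riccati equations give
\begin{equation}\label{eq-ric}
\begin{aligned}
2\Ric_G&=-g''+g'g^{-1}g'-\tfrac12|g'|^2dz^2\\
&=-\zeta_{zz}\cdot o-\zeta_z^i\zeta_z^j\Gamma_{ij}-\tfrac12|\zeta_z\cdot o|^2dz^2 .
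\end{aligned}
\end{equation}
The tensor $\cL_TG$ has vertical part $\zeta_t\cdot o$ and no $dz^2$ part. Its mixed part is dual to $[Z,T]=\zeta_z^i\zeta_t^j[H_i,H_j]$. Hence
\begin{equation}\label{eq-formal}
\cL_TG+2\Ric_G=(\zeta_t-\zeta_{zz})\cdot o+\hat f,
\end{equation}
where
\begin{equation}\label{eq-fhat}
\hat f=-\zeta_z^i\zeta_z^j\Gamma_{ij}-\tfrac12|\zeta_z\cdot o|^2dz^2+dz\otimes[Z,T]^\flat+[Z,T]^\flat\otimes dz .
\end{equation}
By Lemma~\ref{lem-EH}(d), $\hat f$ is orthogonal to the $o_i$ on every fiber. This suggests the law $\zeta_t=\zeta_{zz}$, as long as $\rho$ is much smaller than the distance over which $\zeta$ varies.

\subsection{Two ways through the singular time}
Let $\bS=\R/2\pi\Z$, $I=[-3t_0,t_0]$, and
\[
B=(\bS\times I)\setminus\{(0,0)\},\qquad \ell(z,t)=\bigl(\sin^4(z/2)+t^2\bigr)^{1/4}.
\]
Cut $B$ along the ray $\{z=0,\ t>0\}$. For $\sigma=\pm1$, a \emph{$\sigma$-function} is a function on the cut domain whose two sides are matched by the factor $\sigma$. Regularity across the cut is understood after this matching. For $t\le0$ a $\sigma$-function is an ordinary function. For $t>0$ it is the restriction to $0<z<2\pi$ of a function with $u(z+2\pi,t)=\sigma u(z,t)$.

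Let $p=p^\sigma$ be the $\sigma$-function with
\[
p_t=p_{zz},\qquad p(z,0)=\sin^{2m}(z/2)\quad(0<z<2\pi).
\]
For $t\le0$ it is a trigonometric polynomial that does not depend on $\sigma$. For $t>0$ it solves the periodic or antiperiodic initial value problem.

\begin{lemma}\label{lem-p}
If $t_0\le1/10$ is small enough, then on $B$
\[
|\pd_z^i\pd_t^jp|\le C_{ij}\ell^{2m-i-2j},\qquad |p|+\ell|p_z|\ge c\,\ell^{2m}.
\]
\end{lemma}
\begin{proof}
As $\tau\to0$, the caloric functions $(\tau/2)^{-2m}p(\tau z,\tau^2t)$ converge smoothly away from the origin to a homogeneous solution $q$. For $t<0$, $q(\cdot,t)$ is a rescaled Hermite polynomial, so its zeros are simple. For $t=0$ and $z\neq0$, $|q|=z^{2m}$. For $t>0$, $q$ is the heat extension of $z^{2m}$ if $\sigma=1$, and of $z|z|^{2m-1}$ if $\sigma=-1$. Then $q>0$ in the first case and $q_z>0$ in the second.

Thus $(q,q_z)$ has no zero away from the origin, which proves the lemma for small $\ell$. Elsewhere it follows for small $t_0$ from $p(z,0)>0$.
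\end{proof}

Our solutions will stay close to
\[
\zeta_0=\zeta_0^\sigma=\eps^2\,(p,\,p_z,\,0).
\]

\section{Approximate solutions}\label{sec-approx}

\subsection{Fixing the parameters}
We fix $m\ge200$, the time $t_0$ from Lemma~\ref{lem-p}, and the H\"older exponent $\alpha=1/40$. Constants $c,C$ depend only on $m$, and $\eps$ is chosen small at the end. We put $a=\eps\ell^m$ and note that
\begin{equation}\label{eq-slack}
\ell^{-1}\le Ca^{-1/200}.
\end{equation}
This inequality lets small powers of $a$ absorb all the negative powers of $\ell$ below.

For a $\sigma$-function $\xi$, let $\{\xi\}_k(z,t)$ be its parabolic $C^{k+\alpha}$ norm on the cylinder of radius $c\ell$ about $(z,t)$, after the cylinder is rescaled to unit size. We call an $\R^3$-valued $\sigma$-function $\zeta=\zeta_0+\xi$ \emph{admissible} if
\begin{equation}\label{eq-adm}
\{\xi\}_2\le\eps^{2+1/80}\ell^{2m+1/2}.
\end{equation}
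For small $\eps$, Lemma~\ref{lem-p} then gives $|\xi|\le\frac12|\zeta_0|$ and
\begin{equation}\label{eq-zeta}
ca\le\rho\le Ca\ell^{-1/2},\qquad\{\zeta\}_2\le Ca^2\ell^{-1}.
\end{equation}

\subsection{The spacetime and the background metric}
The flat orbifold $(\R^4/(20\Z)^4)/\pm1$ has sixteen singular points. Let $O^*$ be its regular part. Everything we construct is invariant under translation by $(10\Z)^4$, so we describe it near $x=0$ only. Extend $r=|x|$ from $\{r\le3\}$ to a smooth invariant function on $O^*$ that is at least $3$ elsewhere.

Let $\zeta$ be admissible. The spacetime $\cM=\cM_\zeta$ is obtained from $O^*\times\bS\times I$ as follows. Over $B$, and at each singular point, we glue in the part $\{r<3\}$ of the pullback of $\cX$ by $\zeta$, using the coordinates of Lemma~\ref{lem-EH}(b). If $\sigma=-1$ we match the two sides of the cut by $\iota$. This is consistent because $\iota$ does not change $x$. The fibers over $B$ are Kummer $K3$ surfaces, and the fiber over $(0,0)$ is $O^*$.

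Fix a cutoff function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and let $\chi_0=\chi(r/\ell)$. For $r\le\ell$ define $G,Z,T$ as in \S\ref{sec-slow}. For $r>0$ define
\[
\bar g=g_0+\chi_0(g_\zeta-g_0),\qquad Z=\pd_z+\chi_0\zeta_z^iV_i,\qquad T=\pd_t+\chi_0\zeta_t^iV_i ,
\]
and let $G=dz^2+\bar g$, with $Z$ the unit normal to the fibers. The two definitions agree where both apply, and $G$ is the static flat metric for $r\ge2\ell$. We also put $\bar o_i=\chi_0o_i$. If $\lambda$ is a $\sigma$-function, then $\lambda\cdot\bar o$ is well defined on $\cM$, since $\iota$ reverses $o_i$.

\subsection{Norms}\label{sec-norms}
We use the weights
\[
d=(r^4+\ell^4)^{1/4},\qquad b=\eps d^m,\qquad W=\eps^3d^{\,3m-9/2}.
\]
For $r\le2\ell$ one has $b\approx a$ and $W\approx a^3\ell^{-9/2}$. Since $\varrho\ge ca$ everywhere, and $\varrho\ge cd$ for $r\ge\ell$, \eqref{eq-slack} gives
\begin{equation}\label{eq-Wsmall}
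W\varrho^{-1}\le Cb .
\end{equation}

Cover $\{\varrho=1\}\subset\cX$ by finitely many charts $(y,\zeta)$ and take their dilates. For $r\ge\rho$ use $y=x$. Then each point of $\cM$ is the center of a parabolic cylinder of radius $c\varrho$ in coordinates $(y,z,t)$. On this cylinder $\varrho$ and $d$ vary by a bounded factor. Either the cylinder lies in the flat region, or $\ell$ also varies by a bounded factor.

We record a symmetric $2$-tensor $w$ on the slices by its vertical part, the vertical part of $w(Z,\cdot)$, and $w(Z,Z)$. At each point, $[w]_k$ denotes the parabolic $C^{k+\alpha}$ norm of these components on the cylinder, rescaled to unit size.

Let $\hat\zeta=\varrho^{-2}\zeta$, with $\varrho$ taken at the center, as a function of the rescaled variables. Outside the flat region $\hat\zeta$ is close to a constant in $C^{2+\alpha}$, by \eqref{eq-zeta}. We will use the following observation repeatedly.
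\begin{itemize}
\item[$(*)$] \emph{In these components, $\Rm_G$, $\cL_TG$ and the coefficients of $\nabla$, $\nabla^2$ and $\cL_T$ are smooth functions of the rescaled coordinates and of $\hat\zeta,\hat\zeta_z,\hat\zeta_{zz},\hat\zeta_t$.}
\end{itemize}
Indeed, the brackets of the frame $(Z,\pd_y)$ contain only $\zeta$ and $\zeta_z$. They are differentiated once in $\nabla^2$ and $\Rm_G$. In $[Z,T]$ the terms containing $\zeta_{zt}$ cancel. So all these objects make sense for admissible $\zeta$ that are not smooth, and $[\Rm_G]_0\le C\varrho^{-2}$.

Finally, we identify $\cM_\zeta$ with $\cM_{\zeta_0}$ fiber by fiber. To do so, transport along the segment from $\zeta_0(z,t)$ to $\zeta(z,t)$ with the lifts $\pd_{\zeta^i}+\chi(r/\rho)V_i$, which equal $H_i$ for $r\le\rho$. This identification is the identity for $r\ge C\rho$, and it commutes with dilations and with $\iota$. It therefore changes the norms by bounded factors.

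\subsection{The error}
Define $\cE$ and $f_0$ by
\begin{equation}\label{eq-E}
\cE=\cL_TG+2\Ric_G=(\xi_t-\xi_{zz})\cdot\bar o+f_0 .
\end{equation}

\begin{lemma}\label{lem-error}
One has $f_0=\hat f$ for $r\le\ell$, and $f_0=0$ for $r\ge2\ell$. Moreover
\[
[f_0]_0+|\Ric_G|\le CW\varrho^{-3}.
\]
\end{lemma}
\begin{proof}
The first two statements follow from \eqref{eq-formal}, because $\zeta_0$ is caloric. By \eqref{eq-zeta}, $\zeta_z=O(a^2\ell^{-2})$ and $\zeta_t,\zeta_{zz}=O(a^2\ell^{-3})$. So for $r\le\ell$ every term in \eqref{eq-ric} and \eqref{eq-fhat} is $O(a^4\ell^{-4}\varrho^{-4})$, by Lemma~\ref{lem-EH}(b).

For $\ell\le r\le2\ell$ one has $\hat\zeta=O(a^2\ell^{-3})$, and $G,Z,T$ differ from their flat values by terms quadratic in $\hat\zeta$. So $\cE$, $\Ric_G$ and $(\xi_t-\xi_{zz})\cdot\bar o$ are $O(a^4\ell^{-8})$ there. By $(*)$ the same bounds hold in the H\"older norm. Now use $\varrho\ge ca$.
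\end{proof}

\section{Existence of two smooth solutions}\label{sec-existence}

\subsection{Outline of the existence proof}
We look for $g=G+w$ solving the Ricci--DeTurck equation
\begin{equation}\label{eq-DT}
\cL_Tg=-2\Ric_g+\cL_Yg,\qquad Y=\operatorname{tr}_g(\nabla^g-\nabla^G).
\end{equation}
Then $g$ and $\pd_{\mathfrak t}=T-Y$ form a Ricci flow spacetime. With $P=\cL_T-\Delta_L$, where $\Delta_L$ is the Lichnerowicz Laplacian of $G$, equation \eqref{eq-DT} reads
\begin{equation}\label{eq-w}
\cE+Pw=N(w).
\end{equation}
The remainder $N(w)$ is a sum of terms $w*\nabla^2w$, $\nabla w*\nabla w$ and $\Rm_G*w*w$, with coefficients smooth in $w$. Hence $[N(w)]_0\le C\varrho^{-2}[w]_2^2$ when $[w]_2$ is small.

\begin{theorem}\label{thm-existence}
For small $\eps$ and $\sigma=\pm1$ there are smooth admissible $\zeta^\sigma$ and tensors $w^\sigma$ on $\cM_{\zeta^\sigma}$ with
\[
[w^\sigma]_2\le CW\varrho^{-1},
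\]
which are smooth and solve \eqref{eq-w} for $t\ge-t_0$. For $t\le0$ one has $\zeta^+=\zeta^-$ and $w^+=w^-$.
\end{theorem}

We invert $P$ separately in the inner and outer regions, and match the two inverses up to a small error and a multiple of $\bar o$. The multiple of $\bar o$ is then cancelled by the choice of $\xi$. We call a construction \emph{causal} if its output on $\{t\le0\}$ depends only on its input on $\{t\le0\}$, and not on $\sigma$. Every step will be causal.

Fix a cutoff $\theta(t)$ that vanishes for $t\le-2t_0$ and equals $1$ for $t\ge-\frac32t_0$.

\subsection{The linear equation in the inner region}
Fix $\zeta\ne0$. On the static product $X_\zeta\times\R$ the operator $P$ becomes $P_\zeta=\pd_t-\pd_z^2-L$. Here $L$ is the Lichnerowicz Laplacian on the vertical part, and the rough Laplacian on the other two parts. By Lemma~\ref{lem-EH}(f) and the maximum principle, $L\le0$ and the decaying kernel of $L$ is spanned by the $o_i$.

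Let $\sK_0$ be the heat kernel of the line, multiplied by a compactly supported cutoff that equals $1$ near $(0,0)$. Then
\[
(\pd_t-\pd_z^2)\sK_0=\delta+\psi,
\]
where $\psi$ is smooth and has compact support in $\{t\ge0\}$. Put $\psi_\rho=\rho^{-3}\psi(z/\rho,t/\rho^2)$.

\begin{lemma}\label{lem-inner}
Let $\beta\in\{1,\frac32\}$. Suppose that $f$ vanishes for very negative $t$ and that $[f]_0\le\varrho^{-2-\beta}$. Put
\[
e^i(z,t)=\kappa^{-1}\int_{X_\zeta}\langle f,o_i\rangle,\qquad\lambda=\psi_\rho*e .
\]
Let $w$ be the solution of $P_\zeta w=f+\lambda\cdot o$ that vanishes for very negative $t$ and is bounded on finite time intervals. Then $|e|\le C\rho^{-\beta}$ and $[w]_2\le C\varrho^{-\beta}$.
\end{lemma}
\begin{proof}
By scaling and rotation we may fix $\zeta$, with $\rho=1$. Since $o_i=O(\varrho^{-4})$, the function $e$ is bounded in $C^\alpha$, and $\pi=\sK_0*e$ is bounded in $C^{2+\alpha}$. Thus $[e\cdot o]_0\le C\varrho^{\alpha-4}$ and $[\pi\cdot o]_2\le C\varrho^{\alpha-2}$.

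The tensor $v=w-\pi\cdot o$ solves $P_\zeta v=f-e\cdot o$, and the right hand side is orthogonal to the $o_i$ on each fiber. By the Schauder estimates it suffices to prove $|v|\le C\varrho^{-\beta}$.

Since $|\Rm|\le C\varrho^{-6}$, Kato's inequality gives
\[
(\pd_t-\Delta)|v|\le C\varrho^{-6}|v|+C\varrho^{-2-\beta}.
\]
By Lemma~\ref{lem-EH}(e) we can compare $|v|$ with multiples of $e^{Ct}\varrho^{-\beta}$. So $\varrho^\beta|v|$ is bounded on finite time intervals. We may therefore integrate by parts, and find that $\int\langle v,o_i\rangle$ solves the homogeneous heat equation. Hence it vanishes. Comparison with multiples of $\varrho^{-\beta}$ on $\{\varrho\ge R_0\}$, for a large fixed $R_0$, gives for every $t_1$
\begin{equation}\label{eq-ext}
\sup_{t\le t_1}\varrho^\beta|v|\le C\Bigl(1+\sup_{t\le t_1,\ \varrho\le R_0}|v|\Bigr).
\end{equation}

Suppose the left hand side is unbounded along a sequence of data and times $t_1$. Divide by it and translate in $(z,t)$. By \eqref{eq-ext}, a subsequence converges to a nonzero solution $v$ of $P_\zeta v=0$ on $t\le0$. This limit satisfies $|v|\le\varrho^{-\beta}$ and is orthogonal to the $o_i$ on each fiber.

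The tensor $u=Lv$ solves the same equation. It is $O(\varrho^{-2-\beta})$, so it is bounded in $L^2(X_\zeta)$ uniformly in $(z,t)$. For every $\tau>0$ we have
\[
u(t)=e^{\tau\pd_z^2}e^{\tau L}u(t-\tau),\qquad\|Le^{\tau L}\|_{L^2\to L^2}\le1/\tau .
\]
Letting $\tau\to\infty$ gives $Lu=0$. Since $u=Lv$ is orthogonal to the $o_i$, it follows that $u=0$. Then $Lv=0$, and orthogonality gives $v=0$, a contradiction.
\end{proof}

\subsection{The linear equation in the outer region}
Let $s=r+a^{3/5}$. On the flat spacetime $\R^4/(10\Z)^4\times\bS\times I$, with its origin removed, let $[\,\cdot\,]_k^s$ be the rescaled H\"older norm on cylinders of radius $cs$. Let $P_0$ be the flat heat operator.

\begin{lemma}\label{lem-outer}
There are causal linear maps, defined on data that vanish for $t\le-2t_0$, with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item To a $\sigma$-function $\lambda$ with $\{\lambda\}_0\le\ell^{2m-3/2}$ corresponds a $\sigma$-function $\xi$ with $\xi_t-\xi_{zz}=\lambda$ and $\{\xi\}_2\le C\ell^{2m+1/2}$.
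\item To a tensor $f$ that is invariant under $x\mapsto-x$ and has $[f]^s_0\le Ws^{-3}$ corresponds an invariant $u$ with $P_0u=f$ and $[u]^s_2\le CWs^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Schauder estimates only the pointwise bounds need proof. In (i) we first consider $t\le0$, and put $k=1$, $\gamma=2m+\frac12$, $d=\ell$ and $f=\lambda$. In (ii) we put $k=5$ and $\gamma=3m-\frac{11}2$, divide by $\eps^3$, and work with one component at a time.

In both cases we are on a flat $k$-torus, and $d$ is comparable to the parabolic distance from the origin. For dyadic $\tau$,
\[
\int_{\{d\approx\tau\}}|f|\le C\tau^{\gamma+k}.
\]
Let $n<\gamma<n+1$ with $n$ an integer. For spatial multi-indices $|J|\le n$ choose caloric trigonometric polynomials $h_J$ with $\pd^{J'}h_J(0)=\delta_{JJ'}$ for $|J'|\le n$. Then $|h_J|\le Cd^{|J|}$. With $\sK$ the heat kernel of the torus, define at a spacetime point $Q$
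\[
u(Q)=\int\Bigl\{\sK(Q,Q')-\sum_{|J|\le n}\pd^J\sK(0,Q')\,h_J(Q)\Bigr\}f(Q')\,dQ' .
\]
This solves the equation. It is causal, because $\sK(0,Q')=0$ when $Q'$ lies in $\{t>0\}$.

Write $d=d(Q)$ and $\tau\approx d(Q')$. For $\tau\ge Cd$ the expression in braces is caloric in $Q$ near the origin. Its spatial derivatives of order at most $n$ vanish there, so it is $O(d^{n+1}\tau^{-k-n-1})$. For $\tau\le Cd$ the subtracted terms are $O(d^{|J|}\tau^{-k-|J|})$. Summing over dyadic $\tau$, and using $n<\gamma<n+1$, both contributions are at most $Cd^\gamma$.

It remains to estimate $\int\sK(Q,Q')|f(Q')|$ over $\{d(Q')\le Cd\}$. In (i) this is at most $Cd^\gamma$. In (ii) it is at most $Cd^{\gamma+1}\int\sK s^{-3}$, and we claim that $\int\sK s^{-3}\le Cs(Q)^{-1}$.

The Newtonian potential of $r^{-3}$ in $\R^4$ is $r^{-1}$, which proves the claim if $r(Q)\ge a^{3/5}$. Otherwise, split the integral at parabolic distance $c\ell$ from $Q$. In the near part $a$ is comparable to $a(Q)$, and we get $Ca^{-3/5}$. The far part is at most $C\ell^{-1}\le Ca^{-3/5}$. Since $s\le Cd$, this proves (ii), after averaging over $x\mapsto-x$.

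In (i) it remains to treat $t>0$. Extend $\xi(\cdot,0)$ and $\lambda$ to $z\in\R$ with the factor $\sigma$, and solve the initial value problem. The Gaussian formula gives $|\xi|\le C\ell^\gamma$. The resulting $\sigma$-function solves the equation across $t=0$ on $B$.
\end{proof}

\subsection{Matching the inner and outer solutions}

\begin{proposition}\label{prop-linear}
For each admissible $\zeta$ there is a linear map $f\mapsto(w,\lambda)$, defined for $f$ that vanish for $t\le-2t_0$, with the following properties. Put $Ef=Pw-f-\lambda\cdot\bar o$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $[f]_0\le W\varrho^{-3}$, then $\lambda$ is a smooth $\sigma$-function that vanishes for $t\le-2t_0$, and
\[
[w]_2\le CW\varrho^{-1},\qquad[Ef]_0\le Cb^{1/10}W\varrho^{-3}.
\]
\item If $f=\theta f_0$, or if $[f]_0\le b^{1/20}W\varrho^{-3}$, then
\[
\{\lambda\}_0\le C\eps^{2+1/40}\ell^{2m-3/2}.
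\]
\item The map $(\zeta,f)\mapsto(w,\lambda)$ is causal.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the cutoffs $\chi_k=\chi(r/a^{k/5})$ for $k=2,3,4$. The lengths involved are ordered by
\[
\rho\ll a^{4/5}\ll a^{3/5}\ll a^{2/5}\ll a^{1/5}\ll\ell .
\]

\smallskip\noindent\textbf{Step 1: freezing the parameter.}
Cover $B$ by parabolic cylinders $U_\nu$ of radius comparable to $a^{1/5}$, with bounded overlap. Take a partition of unity $\phi_\nu$, and cutoffs $\tilde\phi_\nu$ supported in $U_\nu$ that equal $1$ on the support of $\phi_\nu$. These functions vary at scale $a^{1/5}$ and do not depend on $\zeta$ or $\sigma$. Only the cylinders that meet $\{t\ge-2t_0\}$ play a role.

Let $\zeta_\nu$ be the value of $\zeta$ at a fixed point of $\overline{U_\nu}$ with the \emph{earliest} time. By \eqref{eq-zeta} and \eqref{eq-slack},
\[
|\zeta-\zeta_\nu|\le Ca^{2+1/5}\ell^{-2}\le Ca^{2+1/10}\quad\text{on }U_\nu .
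\]
The same bound holds in the rescaled $C^{2+\alpha}$ norm on cylinders of radius at most $a^{1/5}$.

Over $U_\nu$ identify the Eguchi--Hanson fibers with $X_{\zeta_\nu}$, by transport along the segment from $\zeta_\nu$ to $\zeta(z,t)$ with the lifts $H_i$. This preserves $r$ and the volume form. Let $P_\nu$ and $o^\nu$ be the operator and the kernel of the frozen product. By $(*)$, $\varrho\ge ca$ and Lemma~\ref{lem-EH}(b), for $r\le2a^{2/5}$ we have
\begin{equation}\label{eq-freeze}
[(P-P_\nu)v]_0\le Ca^{1/10}\varrho^{-2}[v]_2,\qquad[o-o^\nu]_0\le Ca^{2+1/10}\varrho^{-4}.
\end{equation}

\smallskip\noindent\textbf{Step 2: the definition.}
Apply Lemma~\ref{lem-inner} on $X_{\zeta_\nu}$ to $f_\nu=\phi_\nu\chi_3f$, extended beyond $t_0$ as a constant in time if necessary. This gives $w_\nu,e_\nu,\lambda_\nu$. Apply Lemma~\ref{lem-outer}(ii) to $(1-\chi_3)f$, with the components of \S\ref{sec-norms} in the coordinates $x$. This gives $u$. Define
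\[
w=\sum_\nu\chi_2\tilde\phi_\nu w_\nu+(1-\chi_4)u,\qquad\lambda=\sum_\nu\tilde\phi_\nu\lambda_\nu .
\]
The inner construction commutes with $\iota$, so it is well defined on the cylinders that meet the cut.

The values of $w_\nu$ and $\lambda_\nu$ at time $t$ depend only on $\zeta_\nu$ and on the values of $f_\nu$ at times up to $t$. If $U_\nu$ meets $\{t\le0\}$, then it does not meet the cut, and $\zeta_\nu$ is a value taken at a time $t\le0$. This proves (iii).

\smallskip\noindent\textbf{Step 3: proof of (i).}
On the support of $f_\nu$ we have $\varrho\le Ca^{3/5}$. So Lemma~\ref{lem-inner} applies with both values of $\beta$. Together with Lemma~\ref{lem-outer} it gives, for $r\le2\ell$,
\begin{gather}
[w_\nu]_2\le CW\min\{\varrho^{-1},a^{3/10}\varrho^{-3/2}\},\qquad[u]^s_2\le CW(r+a^{3/5})^{-1},\label{eq-pieces}\\
|\lambda_\nu|+a|\pd_z\lambda_\nu|+a^2|\pd_t\lambda_\nu|\le C\sup|e_\nu|\le CWa^{-1}.\label{eq-lambda}
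\end{gather}
The bound for $u$ holds for all $r$, and the bound for $w$ follows. Each $\lambda_\nu$ is smooth, since it is a convolution with $\psi_\rho$.

The error is $Ef=E_1+E_2+E_3$, where
\begin{align*}
E_1&=\sum\chi_2\tilde\phi_\nu(P-P_\nu)w_\nu+(1-\chi_4)(P-P_0)u,\\
E_2&=\sum[P,\chi_2\tilde\phi_\nu]w_\nu-[P,\chi_4]u,\\
E_3&=\sum\chi_2\tilde\phi_\nu\lambda_\nu\cdot(o^\nu-o)-(\chi_0-\chi_2)\,\lambda\cdot o .
\end{align*}
All terms are supported in $\{r\le2\ell\}$. We show that each is at most $Ca^{1/10}W\varrho^{-3}$ in the norm $[\,\cdot\,]_0$.

For the sum in $E_1$ this is \eqref{eq-freeze}. For $r\ge a^{4/5}$ the rescaled coefficients of $P-P_0$ are quadratic in $\hat\zeta$. They are therefore $O(a^4\ell^{-2}r^{-4})=O(a^{4/5}\ell^{-2})$, which handles the last term of $E_1$.

In $E_2$, a derivative of $\tilde\phi_\nu$ gains a factor $\varrho/a^{1/5}\le Ca^{1/5}$. Derivatives of $\chi_2$ are supported where $r\approx a^{2/5}$, and there \eqref{eq-pieces} gives $[w_\nu]_2\le Ca^{1/10}W\varrho^{-1}$. Derivatives of $\chi_4$ are supported where $r\approx a^{4/5}$, and there $[u]_2\le Ca^{1/5}W\varrho^{-1}$.

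By \eqref{eq-lambda}, the H\"older norms of $\lambda_\nu$ and $\lambda$ at scale $\varrho$ are at most $C(\varrho/a)^\alpha Wa^{-1}$. By \eqref{eq-freeze}, the sum in $E_3$ is thus at most
\[
Ca^{1/10}(a/\varrho)^{1-\alpha}W\varrho^{-3}.
\]
The last term of $E_3$ is supported where $r\ge a^{2/5}$, and $[o]_0\le Ca^2\ell^{-1}\varrho^{-4}$. So it is at most
\[
C\ell^{-1}(a/\varrho)^{1-\alpha}W\varrho^{-3}\le Ca^{1/2}W\varrho^{-3}.
\]

\smallskip\noindent\textbf{Step 4: proof of (ii).}
We claim that in both cases
\begin{equation}\label{eq-e}
|e_\nu|\le Ca^{1/20}Wa^{-1}.
\end{equation}
In the second case this follows from Lemma~\ref{lem-inner}.

If $f=\theta f_0$, then $\kappa e_\nu^k$ is $-\theta\phi_\nu$ times the integral of $\chi_3\langle\zeta_z^i\zeta_z^j\Gamma_{ij},o_k^\nu\rangle$ in the frozen metric. Here $|\zeta_z^i\zeta_z^j\Gamma_{ij}|\le CW\varrho^{-3}$ on the whole fiber, with $W$ evaluated at $r=0$. Replacing the frozen metric and kernel by those of $X_{\zeta(z,t)}$ changes the integral by at most
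\[
C\int W\varrho^{-3}\,a^{2+1/10}\varrho^{-4}\le Ca^{1/10}Wa^{-1}.
\]
Removing $\chi_3$ then changes it by at most
\[
C\int_{r\ge a^{3/5}}W\varrho^{-3}\,a^2\ell^{-1}\varrho^{-4}\le Ca^{1/5}\ell^{-1}W .
\]
What remains is zero by Lemma~\ref{lem-EH}(d). This proves \eqref{eq-e}.

By \eqref{eq-e}, the first inequality in \eqref{eq-lambda}, and interpolation,
\[
\{\lambda\}_0\le C(\ell/a)^\alpha a^{2+1/20}\ell^{-9/2}\le Ca^{2+1/40}\ell^{-9/2}\le C\eps^{2+1/40}\ell^{2m-3/2}.
\]
The last step uses $m/40\ge3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-existence}}
Let $\cK$ be the set of quadruples $(\xi^+,h^+,\xi^-,h^-)$ with the following properties:
\begin{itemize}
\item $\xi^\sigma$ is a $\sigma$-function that satisfies \eqref{eq-adm};
\item $h^\sigma$ is a tensor on $\cM_{\zeta_0^\sigma}$ that vanishes for $t\le-2t_0$ and satisfies $[h^\sigma]_0\le b^{1/20}W\varrho^{-3}$;
\item $(\xi^+,h^+)=(\xi^-,h^-)$ for $t\le0$.
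\end{itemize}
This set is nonempty and convex. It is compact for locally uniform convergence.

Given an element of $\cK$, do the following for each $\sigma$. Put $\zeta=\zeta_0+\xi$, and identify $\cM_\zeta$ with $\cM_{\zeta_0}$ as in \S\ref{sec-norms}. Apply Proposition~\ref{prop-linear} to
\[
f=-\theta f_0+h
\]
to obtain $w$ and $\lambda$. Let $\xi'$ be the solution of $\xi'_t-\xi'_{zz}=-\lambda$ from Lemma~\ref{lem-outer}(i), and put
\[
h'=\theta\,\bigl(N(w)-Ef\bigr).
\]
Lemma~\ref{lem-error}, Proposition~\ref{prop-linear} and \eqref{eq-Wsmall} give
\[
\{\xi'\}_2\le C\eps^{2+1/40}\ell^{2m+1/2},\qquad[h']_0\le C(b+b^{1/10})W\varrho^{-3}.
\]
By causality the outputs for the two signs agree for $t\le0$. So for small $\eps$ we have defined a map of $\cK$ into itself.

This map is continuous. Indeed, a convergent sequence in $\cK$ converges locally in $C^{2+\alpha'}\times C^{\alpha'}$ for every $\alpha'<\alpha$. By $(*)$, $f_0$ and the coefficients of $P$ and $N$ converge, and so do the values $\zeta_\nu$. The integrals that define $e_\nu$, $u$ and $\xi'$ converge by dominated convergence. The $w_\nu$ converge by the uniform estimates and the uniqueness of bounded solutions. The sums over $\nu$ are locally finite. Hence $w$ converges locally, with two space derivatives and one time derivative, and $h'$ converges.

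The Schauder--Tychonoff theorem provides a fixed point. Where $\theta=1$ it satisfies
\[
\cE+Pw=(-\lambda\cdot\bar o+f_0)+(f+\lambda\cdot\bar o+Ef)=h+Ef=N(w).
\]
Since $\lambda$ is smooth, so is $\xi$. Hence $\cM_\zeta$, $G$ and $T$ are smooth. Note that near the fiber over $(0,0)$ they are flat and static. Finally, $w$ is a $C^{2+\alpha}$ solution of a quasilinear parabolic system with smooth coefficients for $t>-\frac32t_0$, so it is smooth there. \qed

\section{Uniform $L^\infty$ bound on the scalar curvature}\label{sec-R}

\subsection{Bounding $R$}
Let $g=G+w$ be one of the two solutions, restricted to $|t|\le t_0$. Lemma~\ref{lem-error} and Theorem~\ref{thm-existence} give
\begin{equation}\label{eq-Ricbound}
|\Ric_g|\le CW\varrho^{-3}.
\end{equation}
The right hand side is unbounded on the necks. To bound $R$ we use its evolution equation $\Box R=2|\Ric|^2$, in which
\[
\Box=\pd_{\mathfrak t}-\Delta_g=T-g^{ij}\nabla^G_i\nabla^G_j .
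\]

\begin{lemma}\label{lem-barrier}
For small $\eps$,
\[
\Box\varrho^{-1}\ge\tfrac12\varrho^{-3}-C,\qquad\Box(a^2\varrho^{-1})\ge\tfrac14a^2\varrho^{-3}-C .
\]
\end{lemma}
\begin{proof}
The functions $a^2$ and $\rho^4=4|\zeta|^2$ vanish to high order at $\ell=0$. So both barriers are twice differentiable in space and once in time on all of $\cM$.

Since $Zr^4=Tr^4=0$, the fields $Z$ and $T$ act on $\varrho$ only through $\rho^4$. By \eqref{eq-zeta},
\[
|\pd_z\rho^4|\le Ca^4\ell^{-3},\qquad|\pd_z^2\rho^4|+|\pd_t\rho^4|\le Ca^4\ell^{-4}.
\]
Hence $|T\varrho^{-1}|+|Z^2\varrho^{-1}|\le Ca^2\ell^{-6}\varrho^{-3}\le Ca\varrho^{-3}$. Replacing $g^{ij}$ by $G^{ij}$ costs at most $Cb\varrho^{-3}$, by \eqref{eq-Wsmall}.

For $r\le\ell$ the fibers are minimal in the slices, so $\Delta_G=\Delta_{X_\zeta}+Z^2$, and we apply Lemma~\ref{lem-EH}(e). For $\ell\le r\le3$, $G$ and $\varrho$ differ from the flat metric and $r$ by a relative error $O(a)$, with two derivatives, and $\Delta r^{-1}=-r^{-3}$ in $\R^4$. For $r\ge3$ all terms are bounded. This proves the first inequality.

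For the second, $|\nabla^Gdz|\le C\ell^{-2}$ gives $|\Box a^2|\le Ca^2\ell^{-3}$. Therefore $\varrho^{-1}|\Box a^2|\le Ca\ell^{-3}\le C$. The cross term satisfies
\[
2|\nabla a^2|\,|\nabla\varrho^{-1}|\le Ca^2\ell^{-1}\varrho^{-2}\le\tfrac14a^2\varrho^{-3}+Ca^2\ell^{-2}\varrho^{-1}\le\tfrac14a^2\varrho^{-3}+C .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm-R}
The scalar curvature of $g$ is bounded on $\{|t|\le t_0\}$.
\end{theorem}
\begin{proof}
For $r\le\ell$, \eqref{eq-Ricbound} and $\varrho\ge ca$ give $|\Ric|^2\le Ca^3\ell^{-9}\varrho^{-3}\le Ca^2\varrho^{-3}$. For $r\ge\ell$ they give $|\Ric|^2\le CW^2d^{-6}\le C$. By Lemma~\ref{lem-barrier} there are constants $A,A'$ such that, for both signs and all $0<\delta\le1$,
\[
u_\delta=\pm R-Aa^2\varrho^{-1}-\delta\varrho^{-1}-A't\qquad\text{satisfies}\qquad\Box u_\delta<0 .
\]
As $d\to0$ we have $\varrho^{-1}\to\infty$, while $\varrho|R|\le CW\varrho^{-2}\to0$. Hence $u_\delta\to-\infty$ at the singular points. The sets $\{d\ge\eta\}$ are compact for $\eta>0$, so $u_\delta$ attains its maximum. It can only do so at $t=-t_0$.

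Letting $\delta\to0$ and using $a^2\varrho^{-1}\le C$, we obtain $|R|\le\max_{M_{-t_0}}|R|+C$.
\end{proof}

\subsection{Proof of the Main Theorem}
We now fix $\eps$, and let constants depend on it. Let $\cM^\sigma$ be the part $\{|t|\le t_0\}$ of $\cM_{\zeta^\sigma}$, with the metric $G+w^\sigma$ and the time vector field $T-Y$. Part (i) is contained in Theorem~\ref{thm-existence}.

\smallskip\noindent\emph{Part (ii).}
For $t\ne0$ the slice is a $K3$ bundle over $\bS$. If $t<0$ or $\sigma=1$, it is pulled back by the loop $\zeta(\cdot,t)$ from a bundle over $\R^3\setminus\{0\}$. This space is simply connected, so the slice is $K3\times S^1$.

Suppose $t>0$ and $\sigma=-1$. The necks are bounded by copies of $\R P^3$, so $H_2(K3;\mathbb Q)=\mathbb Q^6\oplus\mathbb Q^{16}$. The first summand comes from the complement of the necks, where the monodromy is the identity. The second is spanned by the sixteen spheres $S_\zeta$. By Lemma~\ref{lem-EH}(c) the monodromy acts on it by $-1$. Since $H_1(K3)=0$, the Wang sequence gives $b_2(M^-_t)=6$.

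\smallskip\noindent\emph{Part (iii).}
Let $\eta$ be small and $|t|\le\eta^2$. The set $\{r\le\eta,\ |z|\le\eta\}\subset M_t$ has sixteen components. Each of its points can be joined within its fiber to $\{r=\eta\}$ by a path of length at most $C\eta$, and there the metric is close to the flat one. So each component has diameter at most $C\eta$.

For $t=0$ this identifies the completion. Collapsing the sixteen components to points changes distances in $M_t$ by at most $C\eta$. Outside them, $M_t$ converges smoothly to $M_0$ as $t\to0$. Now let $t\to0$ and then $\eta\to0$.

\smallskip\noindent\emph{Part (iv).}
The bound on $R$ is Theorem~\ref{thm-R}. We have $|\Rm|\le C\varrho^{-2}$ and $\varrho\ge ca\ge c|t|^{m/2}$, which gives the upper bound for $\Rm$.

Near the sphere $S_\zeta$ over $z=0$, the metric $\rho^{-2}g$ is close in $C^2$ to the product of a fixed Eguchi--Hanson space with a line. Hence $\max|\Rm|\ge c\rho(0,t)^{-2}\ge c|t|^{-m+1/2}$, by \eqref{eq-zeta}. \qed

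\smallskip
The corollary follows because both continuations have first Betti number $1$. Their products with the same torus therefore still have different second Betti numbers.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem-EH}}
Let $I_1,I_2,I_3$ be left multiplication by the imaginary units on $\mathbb H^2\ni q=(q_1,q_2)$, and let $\omega_i=\langle I_i\cdot,\cdot\rangle$. The group $SO(2)$ acts by real rotations of the pair $(q_1,q_2)$, with generator $K=(-q_2,q_1)$. Its moment map is
\[
\zeta^i=\tfrac12\langle I_iK,q\rangle=\langle I_iq_1,q_2\rangle,\qquad\nabla\zeta^i=I_iK .
\]
We take $\cX=(\mathbb H^2\setminus\{0\})/SO(2)$. The fibers $X_\zeta$ are hyperk\"ahler, and for $\zeta\ne0$ they are Eguchi--Hanson spaces \cite{HKLR,Kr}. Put
\[
H_i=I_iK/|q|^2,\qquad\varrho=|q|,\qquad r^4=\varrho^4-4|\zeta|^2\ge0 .
\]
Then $H_i\zeta^j=\delta_{ij}$ and $H_i\varrho^4=8\zeta^i$, so $H_ir^4=0$.

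\smallskip\noindent\emph{Part (a).}
We have $\zeta=0$ exactly when $q_1$ and $q_2$ are real multiples of one quaternion. So $x\mapsto(x,0)$ identifies $X_0$ with the flat cone. For $\zeta\ne0$ the set $\{r=0\}$ in the level set of $\zeta$ is the $3$-sphere $\{q_2=vq_1,\ |q|=\rho\}$, where $v=\zeta/|\zeta|$ is viewed as an imaginary quaternion. On it $SO(2)$ acts by the Hopf action, with quotient $S_\zeta$. The symmetries are left multiplication by nonzero quaternions.

\smallskip\noindent\emph{Parts (b) and (c).}
Transport along rays from $\zeta=0$ preserves $r$ and defines the coordinates $(x,\zeta)$ on $\{r>0\}$. The isometry $\iota(q_1,q_2)=(q_1,-q_2)$ commutes with the $I_i$ and reverses $K$, $\zeta$ and $H_i$. It is the identity on $X_0$, so it is given by $(x,\zeta)\mapsto(x,-\zeta)$.

Hence $g_\zeta$ is even in $\zeta$, while $V_i$ and $o_i$ are odd. The bounds in (b) follow from this, from scaling, and from the compactness of $\{\varrho=1\}$.

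Let $F=d(K^\flat/|q|^2)$ be the curvature of the circle bundle. It is a closed form on $\cX$ with $\iota^*F=-F$, and $\int_{S_\zeta}F=\pm2\pi$ by (a). Transport preserves this integral, which proves (c).

\smallskip\noindent\emph{Part (d).}
The contraction of $\omega_j$ with $H_i$ is $-K^\flat/|q|^2$ if $i=j$. Otherwise it is $\pm d\zeta^k/|q|^2$, where $k$ is the third index. Cartan's formula therefore gives, on the fibers,
\[
D_i\omega_j=-\delta_{ij}F .
\]
Differentiating $\omega_i\wedge\omega_j=0$ for $i\ne j$ shows that $F\wedge\omega_j=0$ for all $j$. So $F$ is anti-self-dual, and hence coclosed.

The structure $I_i$ is determined by the other two K\"ahler forms, so $D_iI_i=0$ and $o_i=-F(\cdot,I_i\cdot)$. This tensor is trace free and divergence free, and $\langle o_i,o_j\rangle$ is a fixed multiple of $|F|^2\delta_{ij}$. The integral of $|F|^2$ is finite and nonzero. It is invariant under dilations and rotations of $\zeta$, which gives the first identity in (d).

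Put $\gamma_{ijk}=\int\langle\Gamma_{ij},o_k\rangle$. The tensor $\Gamma_{ij}-\Gamma_{ji}=\cL_{[H_i,H_j]}g$ is orthogonal to the divergence free tensor $o_k$. So $\gamma_{ijk}=\gamma_{jik}$. Transport preserves the volume form, so differentiating $\int\langle o_j,o_k\rangle=\kappa\delta_{jk}$ along $H_i$ gives $\gamma_{ijk}=-\gamma_{ikj}$. These two symmetries force $\gamma=0$.

\smallskip\noindent\emph{Part (e).}
The tangent space of $X_\zeta$ lifts to the quaternionic line orthogonal to $K$ and the $I_iK$. The Hessian of $\zeta^i$ changes sign under $I_j$ for $j\ne i$, so its trace on this line vanishes. The second fundamental form of the level set thus makes no contribution to $\Delta\varrho^2$, and $\Delta\varrho^2=8$. Since $|\nabla\varrho|\le1$,
\[
\Delta\varrho^{-\beta}=-\beta\varrho^{-\beta-2}\bigl(4-(\beta+2)|\nabla\varrho|^2\bigr)\le-\beta(2-\beta)\varrho^{-\beta-2}.
\]

\smallskip\noindent\emph{Part (f).}
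This is known; see \cite{Bi}. We recall the reason. The parallel forms $\omega_i$ identify a symmetric $2$-tensor with a function and three anti-self-dual forms. On each of these $\Delta_L$ is minus the Hodge Laplacian, so $\Delta_L\le0$.

A decaying harmonic function vanishes. A harmonic anti-self-dual form that is $O(\varrho^{-\beta})$ is in fact $O(\varrho^{-2})$, and so it is closed, by integration by parts. A nonzero constant form times $r^{-2}$ is not closed. Hence the form decays faster and lies in $L^2$. The $L^2$ harmonic forms on $X_\zeta$ are the multiples of $F$ \cite{Hi}. \qed

\begin{thebibliography}{HKLR}
\bibitem[ADS]{ADS} S.~Angenent, P.~Daskalopoulos, N.~\v Se\v sum, \emph{Type II smoothing in mean curvature flow}, arXiv preprint (2021).
\bibitem[AK]{AK} S.~Angenent, D.~Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).
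\bibitem[App]{App} A.~Appleton, \emph{Eguchi--Hanson singularities in $U(2)$-invariant Ricci flow}, arXiv:1903.09936.
\bibitem[At]{At} M.~Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London A 247 (1958).
\bibitem[BK]{BK} R.~Bamler, B.~Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).
\bibitem[Bi]{Bi} O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein I}, Invent. Math. 192 (2013).
\bibitem[BrK]{BrK} S.~Brendle, N.~Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).
\bibitem[CHL]{CHL} L.~Chen, M.~Hallgren, L.~Lavoyer, \emph{K\"ahler--Ricci tangent flows in the analytic minimal model program}, arXiv:2608.19152.
\bibitem[DO]{DO} A.~Deruelle, T.~Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075.
\bibitem[Do]{Do} S.~Donaldson, \emph{Adiabatic limits of co-associative Kovalev--Lefschetz fibrations}, Progr. Math. 324 (2017).
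\bibitem[H]{H} R.~Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II (1995).
\bibitem[Hi]{Hi} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. 211 (2000).
\bibitem[HKLR]{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om, M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).
\bibitem[JK]{JK} D.~Joyce, S.~Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021).
\bibitem[KL]{KL} B.~Kleiner, J.~Lott, \emph{Singular Ricci flows I}, Acta Math. 219 (2017).
\bibitem[Kr]{Kr} P.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).
\bibitem[O1]{O1} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint (September 2026), github.com/openai/math.
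\bibitem[O2]{O2} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint (September 2026), github.com/openai/math.
\bibitem[Se]{Se} N.~\v Se\v sum, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).
\bibitem[ST]{ST} J.~Song, G.~Tian, \emph{The K\"ahler--Ricci flow through singularities}, Invent. Math. 207 (2017).
\bibitem[S1]{S1} M.~Stolarski, \emph{Existence of mean curvature flow singularities with bounded mean curvature}, Duke Math. J. 172 (2023).
\bibitem[S2]{S2} M.~Stolarski, \emph{Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, arXiv preprint (2019).
\bibitem[V]{V} J.~J.~L.~Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa 21 (1994).
\bibitem[W]{W} T.~Walpuski, \emph{$G_2$-instantons on generalised Kummer constructions}, Geom. Topol. 17 (2013).
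\end{thebibliography}

\end{document}
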